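# The Calderón problem from one boundary patch for Lipschitz conductivities and $L^n$ potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that measurements on an arbitrary open piece of the boundary determine a Lipschitz conductivity, in every dimension $n\ge2$ and for every known smooth background metric. The same holds for complex Schrödinger potentials in $L^n$, $n\ge3$. No condition is imposed on the shape of the domain, and the coefficients are not assumed known on or near the boundary.

## 1. Introduction

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge2$. Let $\Omega\Subset M$ be a connected open set with Lipschitz boundary, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. This covers bounded Lipschitz domains in $\mathbb R^n$ and compact manifolds with boundary. Put $p=n$ if $n\ge3$, and fix any $p\in(2,\infty)$ if $n=2$. Consider
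$$Lu=\operatorname{div}_g(\gamma\nabla u)-qu,\qquad a_L(u,w)=\int_\Omega\big(\gamma\langle\nabla u,\nabla w\rangle+quw\big)\,dV_g,$$
where $\gamma$ is positive and Lipschitz on $\overline\Omega$ and $q\in L^p(\Omega;\mathbb C)$.

Let $H^1_\Gamma$ consist of the functions in $H^1(\Omega)$ whose trace has compact support in $\Gamma$. The *local Cauchy data* of $L$ are the pairs
$$\big(u|_{\partial\Omega},\ \gamma\partial_\nu u|_\Gamma\big),\qquad u\in H^1_\Gamma,\quad Lu=0,$$
where $\gamma\partial_\nu u|_\Gamma$ means the functional $a_L(u,\cdot)$ on $H^1_\Gamma$. When $q=0$, these pairs form the graph of the local Dirichlet-to-Neumann map.

**Theorem 1.**

**(a)** Let $\gamma_1,\gamma_2$ be positive Lipschitz functions on $\overline\Omega$. If the operators $\operatorname{div}_g(\gamma_j\nabla\,\cdot)$ have the same local Cauchy data on $\Gamma$, then $\gamma_1=\gamma_2$.

**(b)** Let $q_1,q_2\in L^p(\Omega;\mathbb C)$. If the operators $\Delta_g-q_j$ have the same local Cauchy data on $\Gamma$, then $q_1=q_2$.

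### Previous results

*Rough coefficients, special patches.* For $n\ge3$, the partial data theorems of Bukhgeim–Uhlmann [BU], Kenig–Sjöstrand–Uhlmann [KSU], Isakov [I] and Kenig–Salo [KS] all restrict the geometry. The lowest conductivity regularity in the setting of [KSU] is due to Krupchyk and Uhlmann [KU], who treat $C^{1,\delta}\cap H^{3/2}$ and $W^{1,\infty}\cap H^{3/2+\delta}$. They apply voltages on the whole boundary, measure near a front face, and assume that the conductivities agree to first order on the unmeasured boundary. They remark that going below $3/2$ derivatives seems to need a new approach. Unbounded potentials were treated, under geometric restrictions, by Chung–Tzou [CT] and Selim [S].

*Smooth coefficients, arbitrary patches.* A recent preprint of OpenAI [O1] proves uniqueness from any patch for $C^\infty$ metrics and conductivities, $n\ge3$. Chen, Jiang, Liu and Tao [CJLT1] determine smooth real potentials on any compact manifold with boundary, $n\geq3$, from full data. Uhlmann and Wang [UW] recover potentials near the patch in strictly convex three-dimensional domains. Busch, Liimatainen and Uhlmann [BLU] solve the linearized local problem in analytic backgrounds, and record the nonlinear problem for potentials as open for $n\ge3$. In dimension two, arbitrary patches were treated for differentiable potentials in [IUY, GTz]. They are also allowed when the coefficient is known near the entire boundary [AU].

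*Full Euclidean data.* Uniqueness is due to Sylvester and Uhlmann [SU] for smooth conductivities and to Caro and Rogers [CR] for Lipschitz ones. It is now also known for bounded $W^{1,n}$ conductivities [Ha, CJLT2] and for some Hölder classes in dimension three [L]. For bounded measurable conductivities it holds in the plane [AP] and, according to [O2], fails in dimension three.

### What is new

To my knowledge, Theorem 1 is the first uniqueness theorem in dimensions $n\ge3$ for general non-smooth coefficients and an arbitrary patch.

- Part (a) lowers the regularity in the scalar theorem of [O1] from $C^\infty$ to Lipschitz. It contains the theorems of [KU] and [CR].
- Part (b) solves the local problem for potentials, already new for $q\in L^\infty$ in Euclidean domains.
- On general manifolds of dimension $n\ge3$, both parts are new even with full data.

### Method and credit

We take the class of $L^n$ potentials from Selim's low-regularity theorem [S]. An $L^\infty$ drift and an $L^n$ potential map $H^1$ to $L^2$. They can therefore be absorbed, without being differentiated, by a weighted estimate in which convexification supplies a large constant. As in [S], we also use conformal changes to normalize the geometry.

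We work on $M\times M$ instead of with complex geometrical optics solutions. Our weight is built from the distance function of a negatively curved conformal metric, and the curvature supplies the large constant (Proposition 5).

The overall scheme is that of [O1]; see also [CJLT1]. One forms a mixed Green kernel, continues it towards the diagonal, and takes its flux through small spheres. Those papers assume smooth coefficients, and none of their results is used here. Lemma 3 adapts the $\bar\partial$ proof of Hartogs' theorem. The multiplier identity in Section 6 is a relative of the Pestov identity, whose use for Carleman estimates in negative curvature is due to Paternain and Salo [PS].

## 2. Standard tools

We say that $P$ is *of class $\mathscr P$* if $P=\Delta_g+W+V$, where $W$ is a bounded vector field and $V\in L^p$. The operator $\gamma^{-1}L$ is of this class. Up to a smooth positive factor, the class is unchanged by smooth conformal changes of $g$. The Hölder and Sobolev inequalities give
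$$\|Vu\|_{L^2}\le C\|V\|_{L^p}\|u\|_{H^1}.\tag{2.1}$$

**Regularity** [GT, Chapters 8–9]. Every $H^1_{\rm loc}$ solution of $Pu=0$ lies in $W^{2,p}_{\rm loc}$, hence in $W^{1,\ell}_{\rm loc}$ for all $\ell<\infty$. For small $\delta$,
$$\delta^{n/2}\sup_{B(z,\delta)}|u|+\delta\|\nabla u\|_{L^2(B(z,\delta))}\le C\|u\|_{L^2(B(z,2\delta))}.\tag{2.2}$$
After $B(z,\delta)$ is rescaled to the unit ball, $\delta^2P$ converges, as an operator $W^{2,p}\to L^p$, to a constant coefficient Laplacian. This gives:

**(R)** For small $\delta$ there are solutions in $B(z,\delta)$ with boundary values $1$ and $(x_i-z_i)/\delta$, $1\le i\le n$. After rescaling they converge in $W^{2,p}$ to $1$ and $x_i$ as $\delta\to0$.

**Carleman estimate.** Let $B\subset\mathbb R^n$ be bounded and open. A real function $\alpha$, smooth near $\overline B$, is a *weight* if on $\overline B$ we have $\nabla\alpha\neq0$ and
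$$\nabla^2\alpha(\nabla\alpha,\nabla\alpha)+\nabla^2\alpha(\xi,\xi)>0\quad\text{whenever }\xi\perp\nabla\alpha,\ |\xi|=|\nabla\alpha|.$$
If $\alpha_0$ has no critical point, then $e^{\lambda\alpha_0}$ is a weight for large $\lambda$. For a weight and all large $\tau$,
$$\tau^{3/2}\|e^{\tau\alpha}u\|_{L^2}+\tau^{1/2}\|e^{\tau\alpha}\nabla u\|_{L^2}\le C\|e^{\tau\alpha}Pu\|_{L^2},\qquad u\in H^2_0(B).\tag{2.3}$$
For $\Delta_g$ this is [Hö, Theorem 8.3.1]. The terms $W$ and $V$ are absorbed using (2.1). As usual, (2.3) implies unique continuation: a solution on a connected open set that vanishes on a nonempty open subset is zero.

**Bisolutions.** Let $P,Q$ be of class $\mathscr P$. A *bisolution* is a function $K(x,y)\in H^2_{\rm loc}$ with $P_xK=Q_yK=0$. The operator $P_x+Q_y$ is the product Laplacian plus a bounded drift and a potential that maps $H^1$ to $L^2$. It therefore has interior $H^2$ estimates and unique continuation.

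Moreover,
$$\partial_x^\mu\partial_y^{\mu'}K\in L^2_{\rm loc}\qquad(|\mu|,|\mu'|\le2).\tag{2.4}$$
Indeed, locally $y\mapsto K(\cdot,y)$ is an $H^2$ function with values in the closed subspace of $P$-solutions in $L^2$, and interior estimates in $x$ apply.

**Negative curvature** [P]. Let $h$ be a complete metric of negative curvature on $\mathbb R^n$. Its distance $d(x,y)$ is smooth off the diagonal. A compact connected smooth domain with positive second fundamental form is strictly geodesically convex.

Let $\mathcal T$ denote parallel transport from $y$ to $x$, and $\perp$ the component normal to the geodesic joining them. Suppose the sectional curvatures along this geodesic lie in $[-\kappa_1,-\kappa_0]$, where $0<\kappa_0\le d^{-2}$. Then
$$\nabla^2d\big((\xi,\eta),(\xi,\eta)\big)\ge c\Big(d^{-1}|\xi^\perp-\mathcal T\eta^\perp|^2+\kappa_0d\,\big(|\xi^\perp|^2+|\eta^\perp|^2\big)\Big),\tag{2.5}$$
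$$\frac{n-1}{d}\le\Delta_xd,\ \Delta_yd\le\frac{n-1}{d}+(n-1)\kappa_1d.\tag{2.6}$$
The second line is Laplacian comparison. For the first, the second variation formula bounds the Hessian below by $\int_0^d(|J'|^2+\kappa_0|J|^2)$, where $J$ is the Jacobi field with end values $\xi^\perp,\eta^\perp$. Now use Cauchy–Schwarz and $d\sup|J|^2\le2\int|J|^2+2d^2\int|J'|^2$.

## 3. Reduction to a local statement

Let $L_1,L_2$ be as in either part of Theorem 1, and write $a_j=a_{L_j}$.

### 3.1. Boundary values

In case (a) we have $\gamma_1=\gamma_2$ on $\Gamma$. This is well known, but here is a short proof.

Otherwise, after relabelling, $\gamma_1-\gamma_2\ge c>0$ on $O\cap\Omega$, where $O$ is a neighbourhood of a point of $\Gamma$ and $O\cap\partial\Omega\subset\Gamma$. Take a smaller neighbourhood $O'\Subset O$ and an $H^1$-orthonormal sequence $u_k$ of real $L_1$-solutions with traces supported in $\overline{O'}$. Then $u_k\to0$ in $L^2$, and Caccioppoli's inequality gives $\nabla u_k\to0$ in $L^2(\Omega\setminus O)$. Hence $a_2(u_k,u_k)<a_1(u_k,u_k)$ for large $k$. But equality of the data and Dirichlet's principle give $a_1(u_k,u_k)\le a_2(u_k,u_k)$, a contradiction.

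### 3.2. Green operators

Near a point of $\Gamma$, write $\Omega$ as the region below a Lipschitz graph. Raise the graph by a small bump supported in $\Gamma$. This gives a domain $\widetilde\Omega$ with a connected cap $E_0=\widetilde\Omega\setminus\overline\Omega$.

In case (a), extend $\gamma_j$ to be constant on vertical segments in $E_0$. The extensions are Lipschitz and agree on $E_0$.

In case (b), extend both $q_j$ by one function $q_0\in L^\infty(E_0)$, chosen so that both operators $L_j:H^1_0(\widetilde\Omega)\to H^{-1}(\widetilde\Omega)$ are invertible. This is possible because, for each $j$, the good $q_0$ form an open dense set. Openness is clear. For density, choose $q_0$ in a given open set to minimize the dimension of the kernel, and let $(u_i)$ be a basis of that kernel. The operator is symmetric and Fredholm of index zero. By Lyapunov–Schmidt reduction, the kernel for $q_0+tq'$ is isomorphic to that of a matrix $t\big(\int_{E_0}q'u_iu_l\big)_{i,l}+O(t^2)$. Minimality forces $\int_{E_0}q'u_i^2=0$ for every $q'$. By unique continuation the kernel is trivial.

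Let $\mathcal G_j=(-L_j)^{-1}$. It is symmetric for the bilinear pairing given by $dV_g$. For $F\in C_c^\infty(E_0)$, the restriction of $\mathcal G_1F$ to $\Omega$ is an $L_1$-solution in $H^1_\Gamma$. Replace it in $\Omega$ by the $L_2$-solution with the same local Cauchy data. The resulting function lies in $H^1_0(\widetilde\Omega)$ and solves $-L_2u=F$ weakly. Hence $\mathcal G_1F=\mathcal G_2F$ on $E_0$.

Consider the largest open subset of $\widetilde\Omega$ on which the coefficients agree almost everywhere, and let $E$ be its component containing $E_0$. **We must show that $E=\widetilde\Omega$.** Applying unique continuation, then symmetry, then unique continuation again, we get $\mathcal G_1F=\mathcal G_2F$ on $E$ for all $F\in C_c^\infty(E)$.

We need a crude kernel bound. Sobolev's inequality gives $\|u\|_{L^2(B(z,\delta))}\le C\delta^{3/4}\|u\|_{H^1}$. So $\mathcal G_j$ has norm $O(\delta^{3/2})$ between the $L^2$ spaces of two balls of radius $\delta$. Apply (2.2) in each variable, using symmetry. It follows that off the diagonal $\mathcal G_j$ has a kernel $G_j(x,y)$ that solves the equation in each variable. In compact parts of charts,
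$$|G_j(x,y)|\le C|x-y|^{3/2-n},\qquad\iint_{\delta<|x-y|<2\delta}\big(|G_j|^2+|\nabla_xG_j|^2\big)\le C\delta^{1-n}.\tag{3.1}$$
Also $G_1=G_2$ on $E\times E$.

### 3.3. Normalization

Suppose $E\ne\widetilde\Omega$. Then some coordinate ball contained in $E$ has a boundary point $o\in\widetilde\Omega\setminus E$. We will show that the coefficients agree near $o$, which is a contradiction.

Write $x=(x_1,x')$ and put
$$\mathcal C=\overline{B(-e_1,1)},\qquad B_*=B(0,\tfrac12),\qquad\psi(x)=|x|^2+3x_1.$$
Note that
$$\psi(x)\le x_1\le-|x|^2/2\quad\text{on }\mathcal C.\tag{3.2}$$

Choose coordinates with $o=0$ and $g_{il}(0)=\delta_{il}$. The set $E$ contains arbitrarily small Euclidean balls with $0$ on their boundary. Rotate and dilate one of them to $B(-e_1,1)$, then invert in its boundary sphere. In the new coordinates $B_*\setminus\mathcal C\subset E$. On $B(0,3/4)$, the metric is conformal to one that is as close to Euclidean in $C^2$ as we wish. Modify the latter outside $B_*$ so that it is Euclidean outside $B(0,3/4)$.

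From here to the end of Section 7, $g$ denotes this metric on $\mathbb R^n$. We may assume:

- $\frac9{10}|\xi|\le|\xi|_g\le\frac{11}{10}|\xi|$, $|\sec_g|\le1$, and $\nabla_g^2\psi\ge g$;
- $\partial\mathcal C$ has positive second fundamental form, and $\partial_\nu\psi>0$ on it.

On $B_*$, the equations $L_1u=0$ and $L_2u=0$ take the form $Pu=0$ and $Qu=0$, with $P,Q$ of class $\mathscr P$. Define
$$K(x,y)=\begin{cases}G_1(x,y),&y\notin\mathcal C,\\G_2(x,y),&x\notin\mathcal C,\end{cases}\qquad\text{on }\mathcal X=B_*^2\setminus(\mathcal C^2\cup\operatorname{diag}).$$
This is a well-defined bisolution, since the coefficients agree off $\mathcal C$. From now on,
$$r=|x-y|,\qquad b=n-\tfrac12.$$
Summing (3.1) over dyadic $\delta$ gives
$$\iint_{(B_*\setminus\mathcal C)^2}r^b\big(|K|^2+|\nabla_xK|^2\big)<\infty.\tag{3.3}$$

Let $\partial$ denote the Euclidean gradient in $(x,y)$. The main work is the following local theorem.

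**Theorem 2.** Let $K$ be a bisolution on $\mathcal X$.

(i) There are a ball $N$ centred at $0$ and a bisolution on $N^2\setminus\operatorname{diag}$ that agrees with $K$ on $N^2\cap\mathcal X$. We denote it again by $K$.

(ii) If (3.3) holds, there are a smaller ball $N'$ centred at $0$ and $r_0>0$ such that, for small $\delta$,
$$\iint_{x\in N',\ \delta<r<r_0}r^b\big(|\partial K|^2+r^{-2}|K|^2\big)\le C\delta^{-1/4}.$$

We will use metrics $h=e^{2\sigma}g$ with $\sigma=f(\psi)$, $f'\ge1$ and $f''\ge0$. They are complete. For a two-plane $\pi$, the conformal change formula gives
$$e^{2\sigma}\sec_h(\pi)=\sec_g(\pi)-\operatorname{tr}_\pi\nabla_g^2\sigma-|\nabla\sigma|_g^2+|\operatorname{pr}_\pi\nabla\sigma|_g^2\le-f'(\psi).\tag{3.4}$$
Second fundamental forms transform by $\mathrm{II}_h=e^\sigma(\mathrm{II}_g+(\partial_\nu\sigma)g)$. Hence $\mathcal C$ and the sublevel sets of $\psi$ are strictly convex for every such $h$.

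## 4. A continuation lemma

**Lemma 3.** Let $\alpha,\beta$ be weights on bounded open sets $B_1,B_2$. Put $\mathcal B=B_1\times B_2$ and $\Phi=\alpha(x)+\beta(y)$. Let $S\subset\overline{\mathcal B}$ be compact, with $\Phi<0$ on $S\cap\partial\mathcal B$. Let $K$ be a bisolution on $\mathcal B\setminus S$, and let $\mu>\max(0,\max_S\Phi)$. Then there is a bisolution on $\mathcal B\cap\{\Phi>0\}$ that equals $K$ where $\Phi>\mu$.

*Proof.* Choose a compact neighbourhood $S'$ of $S$ in $\overline{\mathcal B}$ with $\Phi\le\mu$ on $S'$ and $\Phi<0$ on $S'\cap\partial\mathcal B$. Let $\chi$ be smooth, zero near $S$, and one outside $S'$. Let $\eta\in C_c^\infty(\mathcal B)$ equal one near $S'\cap\{\Phi\ge0\}$. Put
$$F=\chi K,\qquad f_1=\eta P_xF,\qquad f_2=\eta Q_yF.$$
Both $f_i$ are supported in $S'$. By (2.4), $f_1$ has two $y$-derivatives in $L^2$ and $f_2$ has two $x$-derivatives in $L^2$. Since $P_x$ and $Q_y$ commute,
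$$\varrho:=Q_yf_1-P_xf_2=[Q_y,\eta]P_xF-[P_x,\eta]Q_yF$$
is an $L^2$ function supported in $\{\Phi\le0\}$. With $\|u\|_\tau=\|e^{\tau\Phi}u\|_{L^2(\mathcal B)}$, we therefore have $\|\varrho\|_\tau\le C$. All constants below are independent of large $\tau$.

By (2.3) and ellipticity, $P:H^2_0(B_1)\to L^2(B_1)$ is injective with closed range. Let $\Pi_\tau$ be the orthogonal projection of $L^2(B_1,e^{2\tau\alpha}dx)$ onto the orthogonal complement of this range. Put $R_\tau=P^{-1}(1-\Pi_\tau)$. By (2.3), $R_\tau$ is uniformly bounded on the weighted space. On $H^2_0(B_1)$ we have $R_\tau P=1$ and $\Pi_\tau P=0$.

Let these operators act in $x$, so that they commute with $Q_y$. Put $U_\tau=R_\tau f_1$. Then
$$Q_yU_\tau-f_2=R_\tau\varrho,\qquad f_1-P_xU_\tau=\Pi_\tau f_1,\qquad Q_y\Pi_\tau f_1=\Pi_\tau\varrho.$$
The function $\Pi_\tau f_1$ has compact support in $y$. So (2.3) for $Q$ gives $\|\Pi_\tau f_1\|_\tau\le C$, and
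$$\|P_xU_\tau-f_1\|_\tau+\|Q_yU_\tau-f_2\|_\tau\le C.\tag{4.1}$$

The norms $\|\cdot\|_\tau$ and $\|\cdot\|_{\tau+1}$ are uniformly equivalent. Hence (2.3) and (4.1) give $\|U_{\tau+1}-U_\tau\|_\tau\le C$. As $\tau\to\infty$ through the integers, $U_\tau$ therefore converges in $L^2_{\rm loc}(\{\Phi>0\})$ to some $U$. By (4.1) and interior estimates for $P_x+Q_y$, it converges in $H^2_{\rm loc}$.

On $\{\Phi>0\}$ we get $P_xU=f_1=P_xF$ and $Q_yU=f_2=Q_yF$. Finally, $\|U_\tau\|_\tau\le C\|f_1\|_\tau\le Ce^{\tau\mu}$, so $U=0$ where $\Phi>\mu$. The required bisolution is $F-U$. ∎

## 5. Proof of Theorem 2(i)

For $k=3,4$, let
$$D_k=\{-\tfrac k{100}<x_1<\tfrac1{100},\ |x'|<\tfrac13\}\Subset B_*,\qquad A=D_3\cap\{x_1<-\tfrac2{100}\}.$$
By (3.2), $\mathcal C$ does not meet the lateral boundaries of these cylinders.

**Step 1: separated points.** *There are a ball $U$ centred at $0$ and a bisolution $K_{\rm far}$ on $(U\times A)\cup(A\times U)$ that agrees with $K$ off $\mathcal C^2$.*

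Take $B_1=B(0,\frac1{200})$ and $B_2=D_4\cap\{y_1<-\frac1{100}\}$. The function
$$\beta_0(y)=(y_1+\tfrac4{100})(-\tfrac1{100}-y_1)e^{y_2}$$
has no critical point in $\overline{B_2}$. It vanishes on $\mathcal C\cap\partial B_2$ and is positive on $\overline A$. Fix $\lambda$ large and then $c>0$ small, so that $\beta=e^{\lambda\beta_0}-1-c$ is a weight that is positive on $\overline A$.

Take $\alpha=\Lambda\psi$, $S=\mathcal C^2\cap\overline{\mathcal B}$ and $\mu=1+\max\beta$. By (3.2), Lemma 3 applies for large $\Lambda$. Its bisolution is defined on $U\times A$ for a small ball $U\subset B_1$.

It is also defined on the connected set $(B_1\cap\{\psi>0\})\times A\subset\mathcal X$, which meets $\{\Phi>\mu\}$ when $\Lambda$ is large. By unique continuation it equals $K$ there, and hence on the connected set $(U\times A)\setminus\mathcal C^2$. Exchanging the variables handles $A\times U$.

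**Step 2: a shrinking family.** Choose $\varepsilon>0$ with $\mathcal C\cap\{\psi\ge-\varepsilon\}\subset U$. Let $\vartheta$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For $t\ge0$, let $d_t$ be the distance of
$$h_t=\exp\big(2\psi+2t\,\vartheta(\psi+\varepsilon)\big)\,g,$$
and put
$$S_t=\{(x,y)\in\mathcal C^2:d_t(x,y)\le3\},\qquad\mathcal O_t=D_3^2\setminus(S_t\cup\operatorname{diag}).$$
The function $d_t(x,y)$ is continuous on $[0,\infty)\times\mathcal C^2$ and nondecreasing in $t$. Measuring Euclidean segments shows that $S_0=\mathcal C^2$, and that
$$(x,y)\in\mathcal C^2,\ d_t(x,y)\ge3\quad\Longrightarrow\quad\max(\psi(x),\psi(y))>-\varepsilon.\tag{5.1}$$

Call $t$ *good* if $K|_{\mathcal O_0}$ extends to a bisolution $K_t$ on $\mathcal O_t$. We show that every $t$ is good.

First, $K_t$ is unique and agrees with $K_{\rm far}$ wherever both are defined. To see this, let $(x,y)\in\mathcal O_t\cap\mathcal C^2$, say with $\psi(x)\ge\psi(y)$. Move $x$ away from $y$ along the $h_t$-geodesic through them. The distance increases, and so does $\psi(x)$, by strict convexity of the sublevel sets. By (5.1), $x$ stays in $U$ until just after it leaves $\mathcal C$. This path joins $(x,y)$ to $\mathcal O_0$ within $\mathcal O_t$. If it starts in the domain of $K_{\rm far}$, it stays there. Unique continuation gives both assertions.

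For $t>0$ we have $\mathcal O_t=\bigcup_{t'<t}\mathcal O_{t'}$. So the good values form a closed interval containing $0$. It remains to pass beyond a good value $t$.

**Step 3: local continuation.** Consider the compact set
$$\Sigma=\{(x,y)\in\mathcal C^2:d_t(x,y)=3,\ x_1\ge-\tfrac1{40},\ y_1\ge-\tfrac1{40}\}\subset D_3^2\setminus\operatorname{diag}.$$
We claim that near each $z=(x^0,y^0)\in\Sigma$ there is a bisolution $K_z$ equal to $K_t$ off $S_t$.

If $\min(x^0_1,y^0_1)=-\frac1{40}$, then (5.1) puts $z$ in the domain of $K_{\rm far}$, and we take $K_z=K_{\rm far}$.

Otherwise, take $h_t$-normal coordinates $X$ at $x^0$ and $Y$ at $y^0$. Choose their first axes tangent to the geodesic segment joining the two points, and pointing out of it. By (2.5), for some $c>0$,
$$d_t\ge3+X_1+Y_1+2c(|X'|^2+|Y'|^2)-C(|X|+|Y|)^3.$$
The function $\alpha_0(X)=X_1+c|X'|^2-\frac c2X_1^2$ is a weight for $h_t$ near $0$. On a product of balls of small radius $\rho$, put $\Phi=\alpha_0(X)+\alpha_0(Y)+c\rho^2/8$. Then
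$$\Phi\le\frac{c\rho^2}8-\frac c4\big(|X|^2+|Y|^2\big)\quad\text{on }S_t.$$
So Lemma 3 applies, with the metric $h_t$, for every $\mu>\Phi(z)=c\rho^2/8$.

Near $z$, the set $S_t$ is defined by $d_t\le3$ and by those of the inequalities $|x+e_1|\le1$, $|y+e_1|\le1$ that are equalities at $z$. Each of these defining functions has positive derivative along $\partial_{X_1}+\partial_{Y_1}$, because $\mathcal C$ is strictly convex. Thus $S_t$ is locally the region below a continuous graph.

Choose a neighbourhood $\mathcal V\subset\{\Phi>0\}$ of $z$ with $\mathcal V\setminus S_t$ connected, and then take $\mu<\sup_{\mathcal V}\Phi$. The bisolution of Lemma 3 equals $K_t$ on a nonempty open subset of $\mathcal V\setminus S_t$, hence on all of it. This proves the claim.

**Step 4: gluing.** Take each $K_z$ on a Euclidean ball $B(z,3\rho_z)$. In the second case of Step 3, take this ball inside $\{x_1,y_1>-\frac1{40}\}$.

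Suppose $B(z,\rho_z)$ meets $B(w,\rho_w)$ and $\rho_z\le\rho_w$. Then $B(z,\rho_z)\subset B(w,3\rho_w)$. The ball $B(z,\rho_z)$ contains points outside $S_t$, so $K_z=K_w$ on it by unique continuation.

Therefore the following bisolutions are compatible: $K_t$, the $K_z$ on the balls $B(z,\rho_z)$, and $K_{\rm far}$ restricted to $\{\min(x_1,y_1)<-\frac1{40}\}$. By (5.1) and compactness, their domains cover $\mathcal O_{t'}$ for some $t'>t$. Hence every $t$ is good.

If $x\ne y$ and $\psi(x)>-\varepsilon$, then $d_t(x,y)\to\infty$. So any ball $N\subset D_3\cap\{\psi>-\varepsilon\}$ centred at $0$ has the required property. ∎

## 6. A weighted estimate outside a tube

Let $s$ be large, $c_0\in\mathbb R$, $\sigma=s\psi+c_0$ and $h=e^{2\sigma}g$. Let $d$ be the distance of $h$, and put $\kappa=se^{-2\sigma(x)}$. In this section, constants and the threshold for $s$ are independent of $c_0$, and constants are independent of $s$.

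Suppose $x\in B_*$ and $r\le10s^{-2}$. On $B(x,2r)$ we have $\sigma=\sigma(x)+O(sr)$. The geodesic from $x$ to $y$ therefore stays in this ball and has Euclidean length at most $2r$. The Christoffel symbols of $h$ there are $O(s)$. Together with (3.4), this gives
$$\tfrac12\le\frac d{e^{\sigma(x)}r}\le2,\qquad\mathcal T=I+O(sr),\qquad-Cs\kappa\le\sec_h\le-\frac\kappa2,\qquad\kappa d^2\le Cs^{-3}.\tag{6.1}$$

In the next lemma, all derivatives, norms and volumes are those of $h$, and $\Box=\Delta_x-\Delta_y$. Put $Hu=\nabla_xu+\mathcal T\nabla_yu$ and
$$\mathcal A_1=\iint_{d>1}d^b\big(d^{-2}|Hu|^2+\kappa|\nabla_y^\perp u|^2\big),\qquad\mathcal A_2=\iint_{d>1}\kappa d^b\big(|\nabla u|^2+d^{-2}|u|^2\big).$$

**Lemma 4.** If $u$ is smooth and compactly supported in $B_*^2\cap\{r<s^{-2}\}$, then
$$\mathcal A_1+\mathcal A_2\le C\iint_{d>1}d^b\big(|\Box u|^2+\kappa d^2|\Delta_yu|^2\big).$$
No boundary condition is imposed at $d=1$.

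*Proof.* We may assume that $u$ is real.

*Estimate of $\mathcal A_1$.* Let $\Xi=(\nabla_xu,-\nabla_yu)$, so that $\operatorname{div}\Xi=\Box u$. For a smooth function $\Psi(x,y)$, integrate $\operatorname{div}((\Xi\Psi)\Xi)$ and integrate by parts once more. This gives
$$\iint\nabla^2\Psi(\Xi,\Xi)=-\iint(\Box u)\,\Xi\Psi+\frac12\iint(\Box\Psi)\big(|\nabla_xu|^2-|\nabla_yu|^2\big).\tag{6.2}$$

Take $\Psi=F(d)$ with $F'(t)=t^{b-1}\zeta(t)$, where $0\le\zeta\le1$ is smooth, nondecreasing, and zero for $t\le1$. Then $F''\ge(b-1)t^{b-2}\zeta$, and $b>1$. Up to sign, $\Xi d$ is the component of $Hu$ along the geodesic. Hence (2.5) gives
$$\nabla^2\Psi(\Xi,\Xi)=F''(\Xi d)^2+F'\nabla^2d(\Xi,\Xi)\ge c\,\zeta(d)\big(d^{b-2}|Hu|^2+\kappa d^b|\nabla_y^\perp u|^2\big).$$

Since $|\nabla_xd|=|\nabla_yd|=1$, we have $\Box\Psi=F'\Box d$. By (2.6) and (6.1), $|\Box d|\le Cs\kappa d\le Cs^{-1/2}\kappa^{1/2}$. Also
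$$\big||\nabla_xu|^2-|\nabla_yu|^2\big|\le2|Hu||\nabla u|.$$
Insert these bounds in (6.2), apply Cauchy–Schwarz, and let $\zeta\uparrow1_{(1,\infty)}$. We obtain
$$\mathcal A_1\le C\iint_{d>1}d^b|\Box u|^2+Cs^{-1}\mathcal A_2.\tag{6.3}$$

*Estimate of $\mathcal A_2$.* Fix $x$, and write $t=d(x,\cdot)$ and $u_t=\langle\nabla_yu,\nabla t\rangle$. Let $m=(t^{b+1}-1)_+$, a Lipschitz function of $t$. Multiplying $\Delta_yu$ by $mu_t$ and integrating in $y$ gives
$$\frac12\int(m'-m\Delta t)u_t^2+\int m\,\nabla^2t(\nabla_yu,\nabla_yu)=-\int mu_t\Delta_yu+\frac12\int(m'+m\Delta t)|\nabla_y^\perp u|^2.$$
Here $\nabla^2t\ge0$. By (2.6) and (6.1), $0\le t\Delta t\le n$ on the support of $u$. Since $b+1=n+\frac12$, we have $m'-m\Delta t\ge t^b/2$ for $t>1$. Therefore
$$\int_{t>1}t^bu_t^2\le C\int_{t>1}t^b\big(|\nabla_y^\perp u|^2+t^2|\Delta_yu|^2\big).$$

Next, $\operatorname{div}(\zeta t^{b-1}\nabla t)\ge(b-1)\zeta t^{b-2}$. Multiply by $u^2$, integrate by parts, and let $\zeta\uparrow1_{(1,\infty)}$. This gives Hardy's inequality
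$$\int_{t>1}t^{b-2}u^2\le C\int_{t>1}t^bu_t^2.$$

Multiply the last two inequalities by $\kappa(x)$ and integrate in $x$. Since $|\nabla_xu|\le|Hu|+|\nabla_yu|$ and $\kappa d^2\le1$, we get
$$\mathcal A_2\le C\mathcal A_1+C\iint_{d>1}\kappa d^{b+2}|\Delta_yu|^2.$$
For large $s$, this and (6.3) prove the lemma. ∎

We now return to Euclidean norms and Lebesgue measure, and add the rough terms. Put
$$Z=\partial_x+\partial_y,\qquad e(v)=|\partial v|^2+r^{-2}|v|^2+r^{-2}|Zv|^2,\qquad\mathcal L=P_x-e^{2\sigma(x)-2\sigma(y)}Q_y.$$

**Proposition 5.** For large $s$ and all $v\in H^2$ compactly supported in $B_*^2\cap\{r<s^{-2}\}$,
$$\iint_{d>1}d^b\,e(v)\le Cs^2\iint_{d>1}d^b\big(|\mathcal Lv|^2+r^2|Q_yv|^2\big).$$

*Proof.* By density, assume $v$ is smooth. Apply Lemma 4 to
$$u=\omega v,\qquad\omega=e^{-(n-2)(\sigma(x)+\sigma(y))/2}.$$
This factor cancels the first-order term in the conformal change of the Laplacian:
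$$\Delta_{h,x}u=\omega e^{-2\sigma(x)}\big(\Delta_{g,x}v+O(s^2)v\big),$$
and likewise in $y$. Moreover $\partial u=\omega(\partial v+O(s)v)$. By (6.1), the covector corresponding to $Hu$ has components
$$\omega\Big(Zv+O(sr)\big(|\partial v|+r^{-1}|v|\big)\Big).$$
The product volume of $h$ is comparable to $e^{2n\sigma(x)}dx\,dy$, and $\omega$ is comparable to $e^{-(n-2)\sigma(x)}$.

Put $\mathcal J=\iint_{d>1}d^b(|\partial v|^2+r^{-2}|v|^2)$. When we substitute the formulas above, all powers of $e^{\sigma(x)}$ outside the factor $d^b$ cancel. Using $s^2\le r^{-1}$, we find
$$s\mathcal J\le C\mathcal A_2,\qquad\iint_{d>1}d^br^{-2}|Zv|^2\le C\mathcal A_1+Cs^2\mathcal J,\tag{6.4}$$
$$\mathcal A_1+\mathcal A_2\le C\iint_{d>1}d^b\Big(\big|\Delta_{g,x}v-e^{2\sigma(x)-2\sigma(y)}\Delta_{g,y}v\big|^2+sr^2|\Delta_{g,y}v|^2\Big)+C\mathcal J.\tag{6.5}$$

Replacing the Laplacians in (6.5) by $P_x$ and $Q_y$ costs at most $C\mathcal J$. This is immediate for the drifts. For a potential $V(y)$, fix $x$ and split $\{d>1\}$ into the annuli $\{2^i<d(x,\cdot)<2^{i+1}\}$, $i\ge0$. By (6.1) and Rauch comparison, those that meet the support are uniformly bi-Lipschitz to round Euclidean annuli of radius comparable to $r$. On each of them, (2.1) and scaling give
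$$\int|Vv|^2dy\le C\int\big(|\partial_yv|^2+r^{-2}|v|^2\big)dy.$$
Multiply by $2^{ib}$, sum, and integrate in $x$. A potential $V(x)$ is treated by fixing $y$.

By (6.4), $C\mathcal J\le C's^{-1}\mathcal A_2$, so this term is absorbed for large $s$. Finally, (6.4) gives $\iint_{d>1}d^be(v)\le Cs(\mathcal A_1+\mathcal A_2)$. ∎

## 7. Proof of Theorem 2(ii)

**Localization.** Put $\theta=1/(10n)$. Choose $\epsilon\in(0,\frac18)$ with $\mathcal C\cap\{\psi\ge-2\epsilon\}\subset N$. Let $\eta\in C_c^\infty(N\cap\{\psi<\theta\epsilon\})$ equal one near this compact set. Put
$$\varphi=\psi(x)+\epsilon,\qquad\epsilon_1=(1+\theta)\epsilon\le\tfrac14,\qquad v=\eta(x)K(x,y).$$
We only consider points with $x\in\operatorname{supp}\eta$, so that $\varphi\le\epsilon_1$.

Fix $r_0>0$ small, and let $\mathcal W=\{\varphi>-\epsilon,\ 0<r<r_0\}$. On $\mathcal W$ we have $Q_yv=0$ and $P_xv=[P,\eta]K$. The latter is supported where both $x$ and $y$ lie outside $\mathcal C$. By (3.3),
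$$\iint_{\mathcal W}r^b|P_xv|^2<\infty.\tag{7.1}$$

For large integers $k$, define
$$\sigma_k=k^2\varphi+10k,\qquad\lambda_k=\sigma_k+\log r,\qquad w_k=e^{bk^2(\varphi-\epsilon_1)}r^b,$$
$$\mathcal R_k=\{\varphi\ge-8/k,\ \lambda_k>1,\ r<r_0\},\qquad I_k=\iint_{\mathcal R_k}w_k\,e(v).$$
Each $I_k$ is finite, because $\mathcal R_k$ stays away from the diagonal. Also $w_k\le w_{k-1}\le r^b$. We will prove
$$I_k\le Ck^8(I_{k-1}+1).\tag{7.2}$$

**The cutoff.** Use Section 6 with $s=k^2$ and $\sigma=\sigma_k$. Where $r<s^{-2}$, (6.1) shows that $|\log d-\lambda_k|<1$. It also shows that $d^b$ is uniformly comparable to a constant multiple of $w_k$.

Put $\chi=\chi_1(k\varphi)\chi_2(\lambda_k-k)$, where $\chi_1,\chi_2$ are fixed smooth functions such that:

- $\chi_1=0$ on $(-\infty,-8]$ and $\chi_1=1$ on $[-7,\infty)$;
- $\chi_2=1$ on $(-\infty,-1]$ and $\chi_2=0$ on $[0,\infty)$.

On $\operatorname{supp}\chi$ we have $\sigma_k\ge2k$ and $\lambda_k\le k$. So $r\le e^{-k}<\min(r_0,s^{-2})$ there.

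The difference $\lambda_k-\lambda_{k-1}=(2k-1)\varphi+10$ is at most $k/2+10$ everywhere, and at most $-3$ where $\varphi\le-7/k$. This has two consequences.

1. *On $\mathcal R_k\setminus\mathcal R_{k-1}$, we have $d>1$ and $\chi=1$ locally.* Indeed $\lambda_{k-1}\le1<\lambda_k$ there. Hence $\varphi>-7/k$ and $\lambda_k\le k/2+11<k-1$.
2. *The set $\operatorname{supp}\partial\chi\cap\{d>1\}$ lies in $\mathcal R_{k-1}$.* Indeed $\lambda_k>-1$ there, and either $\varphi\le-7/k$ or $\lambda_k\ge k-1$. In both cases $\lambda_{k-1}>1$.

**The commutators.** Since $Zr=0$ and $s\le r^{-1}$,
$$|\partial\chi|\le Cr^{-1},\qquad|\partial^2\chi|\le Cr^{-2},\qquad|Z\chi|\le Cs,\qquad|\partial Z\chi|\le Csr^{-1}.$$
The first-order coefficients of $\mathcal L$ are uniformly bounded, and its principal part is
$$g^{il}(x)Z_i(\partial_{x_l}-\partial_{y_l})+O(sr)\,\partial_y^2.$$
It follows that
$$|[\mathcal L,\chi]v|^2+r^2|[Q_y,\chi]v|^2\le Cs^2e(v).$$

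Apply Proposition 5 to $\chi v$, after cutting it off near the diagonal inside $\{d<\frac12\}$. This extra cutoff changes neither side of the estimate. The two consequences above and (7.1) give
$$\iint_{\mathcal R_k\setminus\mathcal R_{k-1}}w_k\,e(v)\le Cs^2\big(s^2I_{k-1}+1\big).$$
This proves (7.2). By induction, $I_k\le e^{Ck\log k}$.

**Conclusion.** Let $N'$ be a ball centred at $0$ on which $\eta=1$ and $\varphi>(1-\theta)\epsilon$. Given small $\delta$, take the least $k$ with $(1-\theta)\epsilon k^2\ge\log(1/\delta)$. The region $\{x\in N',\ \delta<r<r_0\}$ lies in $\mathcal R_k$, and $w_k\ge e^{-2b\theta\epsilon k^2}r^b$ on it. The integral in Theorem 2(ii) is therefore at most
$$\exp\big(2b\theta\epsilon k^2+Ck\log k\big)=\delta^{-2b\theta/(1-\theta)-o(1)}.$$
Since $2b\theta/(1-\theta)<\frac14$, the proof is complete. ∎

## 8. Proof of Theorem 1

Return to Section 3.3, with $g$ again the original metric. Extend the mixed kernel $K$ by Theorem 2. After shrinking $N'$, (R) gives a nowhere vanishing $L_2$-solution $u_0$ on $N'$. In case (a), take $u_0=1$.

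**The flux operator.** Let $u$ solve $L_2u=0$ in a ball $B\subset N'$. For $x\in B$, define
$$Tu(x)=\int_B\gamma_2\,\big\langle u\nabla_yK(x,\cdot)-K(x,\cdot)\nabla u,\ \nabla\chi\big\rangle\,dV_g,$$
where $\chi\in C_c^\infty(B)$ equals one near $x$. The field $\gamma_2(u\nabla_yK-K\nabla u)$ is divergence free away from $x$, so $Tu(x)$ does not depend on $\chi$.

Keeping $\chi$ fixed as $x$ varies locally, and using (2.4), we get $L_1Tu=0$. If $x\notin\mathcal C$, choose $\chi$ supported outside $\mathcal C$. Then $K=G_2$ in the integral, and
$$Tu(x)=\mathcal G_2\big(-L_2(\chi u)\big)(x)=u(x).$$
Put $m=Tu_0/u_0\in W^{2,p}_{\rm loc}(N')$. Then $m=1$ on $N'\setminus\mathcal C$.

**The operator $T$ is multiplication by $m$.** Let $B'\Subset B$ and $x\in B'$. The solution $w=u-\frac{u(x)}{u_0(x)}u_0$ vanishes at $x$. It is locally bounded in $W^{1,16n}$, uniformly in $x$. By the Morrey and Hölder inequalities,
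$$\int_{B(x,2\delta)}\big(\delta^{-2}|w|^2+|\nabla w|^2\big)\le C\delta^{n-1/8}.$$

Compute $Tw(x)=Tu(x)-m(x)u(x)$ with a cutoff whose gradient is $O(1/\delta)$ and is supported in $\{\delta<r<2\delta\}$. Cauchy–Schwarz and Theorem 2(ii) give
$$\int_{B'}|Tu-mu|^2\le C\delta^{n-1/8}\iint_{x\in B',\ \delta<r<2\delta}\big(|\partial K|^2+r^{-2}|K|^2\big)\le C\delta^{n-1/8-b-1/4}=C\delta^{1/8}.$$
Letting $\delta\to0$ yields $Tu=mu$.

**The coefficients agree.** Write $P_j=\gamma_j^{-1}L_j=\Delta_g+W_j+V_j$. For every $L_2$-solution $u$ in a ball contained in $N'$, we have almost everywhere
$$0=P_1(mu)-mP_2u=\big\langle2\nabla m+m(W_1-W_2),\nabla u\big\rangle+(P_1m-V_2m)u.$$

Fix $z\in N'$ and use the $n+1$ solutions in $B(z,\delta)$ given by (R). Their vectors $(u,\nabla u)$ are linearly independent on a subset of $B(z,\delta)$ whose relative measure tends to one. Both coefficients in the last equation vanish on that subset. By Lebesgue's density theorem,
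$$2\nabla m+m(W_1-W_2)=0,\qquad P_1m=V_2m\qquad\text{a.e. in }N'.\tag{8.1}$$

In case (a), $m=T1$ solves $L_1m=0$ and equals one on an open set. By unique continuation $m\equiv1$. Then (8.1) gives $\nabla\log\gamma_1=\nabla\log\gamma_2$ in $N'$. The conductivities agree off $\mathcal C$, so they agree in $N'$.

In case (b), $W_1=W_2=0$. So (8.1) gives $m\equiv1$, and then $q_1=q_2$ in $N'$.

In both cases the coefficients agree near $o$, which contradicts $o\notin E$. Hence $E=\widetilde\Omega$, and Theorem 1 follows. ∎
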